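\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{prf}[1][Proof]{\begin{proof}[#1]}{\end{proof}}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
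\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Vf}{\mathfrak{V}}
\newcommand{\Yf}{\mathfrak{Y}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}

\title{Non-existence of equivariant semistable models of the Lubin-Tate tower in height at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for $n\geq 3$, the Lubin-Tate tower for $\GL_n$ over a $p$-adic field has no Hecke equivariant system of semistable models with finite transition maps. This remains true if toroidal models are allowed and if all points with extra endomorphisms are removed. Thus Weinstein's construction in height two has no analogue in higher height. The obstruction comes from a structure theorem for non-degenerate $p$-adic Lie towers: near a point, the deep levels of such a tower are isomorphic to larger and larger open subgroups of a $p$-divisible group.
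\end{abstract}

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$ and let $n\geq 2$ be an integer. The Lubin-Tate tower $\{\MM_m\}_{m\geq 0}$ parametrizes deformations, with level structures, of a one-dimensional formal $\OO_K$-module of height $n$. Its layers are smooth rigid spaces of dimension $n-1$, and its limit $\MM_\infty$ is a perfectoid space with an action of $\GL_n(K)$. The local Langlands and local Jacquet-Langlands correspondences occur in its $l$-adic cohomology \cite{HT}. A semistable model of the whole tower, compatible with the group action, would express this cohomology in terms of varieties over finite fields.

Many such varieties are known. Yoshida \cite{Yos} found a Deligne-Lusztig variety at the first level. At infinite level, affinoids with good reduction around CM points were constructed by Boyarchenko-Weinstein \cite{BW}, Imai-Tsushima \cite{IT} and Tokimoto \cite{Tok}, and recently by Onishi \cite{Oni} for partially ramified CM fields. Takaya \cite{Tak} has carried the method over to other local Shimura varieties. For $n=2$ and $p$ odd, Weinstein \cite{Wei} went further. He assembled such affinoids into an equivariant semistable covering of the complement of the CM points in $\MM_\infty$, and showed that it descends to the finite levels.

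It is natural to ask whether the affinoids of higher height also belong to an equivariant semistable model of the tower. As in height two, one should first remove the \emph{special} points, at which the formal module has extra endomorphisms. Ivanov and Weinstein \cite{IW} proved that, in each connected component, the complement of the special locus is cohomologically smooth. This is what one would expect if such a model existed.

In this paper we show that it does not exist for any $n\geq 3$. The obstruction is $p$-adic. We attach a $p$-divisible group of dimension $n-1$ to each point of $\MM_\infty$, and prove that its Lie algebra determines the volume of the largest polydisc through that point at deep level. On a formal fiber of a smooth model this volume is constant. We then find hypersurfaces in $\MM_\infty$ near which this constancy is incompatible with the group action.

\paragraph{Outline of the paper and main results.}
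In Section~\ref{sec:group}, we recall the classification of $p$-divisible groups over $\OO_C$, where $C$ is the completed algebraic closure of $K$, and study how the norm defined by the Lie algebra varies. In Section~\ref{sec:model}, we define toroidal models, which include semistable and polystable ones. A \emph{toroidal tower} over an open subspace of $\MM_\infty$ consists of such models at infinitely many levels, with finite transition maps. We also define what it means for a toroidal tower to be \emph{Hecke compatible}. This condition holds if $\SL_n(K)$ acts on the tower of models. It also holds if the tower extends to all small compact open levels.

The main theorem is stated in Section~\ref{sec:main}. Let $\Omega\subset\mathbb{P}^{n-1}$ be the Drinfeld space and let $\HT\colon\MM_\infty\to\Omega$ be the Hodge-Tate period map. Let $Z$ be the set of $z\in\Omega(C)$ for which some ratio $\ell_1(z)/\ell_2(z)$ of two $K$-linear forms has degree exactly $2$ over $K$. It is a union of hyperplane sections of $\Omega$.

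\begin{thm}[Theorem~\ref{thm:main}]
Let $V$ be an open subspace of $\MM_\infty$.
\begin{enumerate}
\item If $V$ admits a Hecke compatible toroidal tower, then $\HT(x)\notin Z$ for every $x\in V(C)$.
\item Suppose that $n\geq 3$ and that $V$ contains every non-special point of $\MM_\infty(C)$. Then $V$ admits no Hecke compatible toroidal tower. In particular, it admits no $\GL_n(K)$-equivariant tower of semistable models with finite transition maps.
\end{enumerate}
\end{thm}

For $n=2$ the points above $Z$ are exactly the CM points, so that (i) matches Weinstein's theorem. We do not treat local fields of positive characteristic. We also do not decide whether a single layer $\MM_m$ has a semistable model; see Remark~\ref{rem:scope}.

In Section~\ref{sec:tower}, we consider an arbitrary torsor $\widetilde X\to X$ under a $p$-adic Lie group $\exp(\Lambda)$, over a smooth rigid space of dimension $d$. For $x\in\widetilde X(C)$, Kummer theory gives a linear map $\theta_x$ from the tangent space of $X$ to $\Lambda\otimes C$. If $\theta_x$ is injective, the pair $(\Lambda,\operatorname{Im}\theta_x)$ defines a $p$-divisible group $G$ of dimension $d$. We prove that the layers $X_m=\widetilde X/\exp(p^m\Lambda)$ contain neighborhoods of $x$ which are isomorphic to open subgroups exhausting the generic fiber of $G$. We also prove that the Kobayashi volume of $X_m$ at $x$, suitably normalized, converges to the volume of $\Lie G$ (Theorem~\ref{thm:limit}).

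In Section~\ref{sec:LT}, we compute $\theta_x$ for the Lubin-Tate tower, working in the universal cover of the formal module. In Section~\ref{sec:prf}, we move a point towards the boundary by a one-parameter subgroup of $\SL_n(K)$. The associated $p$-divisible group then degenerates to a product of one-dimensional groups. The height of one factor drops along $Z$, and this yields the main theorem.

Several ingredients have known antecedents. The map $\theta_x$ is an elementary pointwise substitute for the geometric Sen operator of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. The formula in Proposition~\ref{prop:LT} is the one known for that operator \cite{Pan,DRC}; we prove it directly and do not use the comparison. The idea of linearizing $\MM_\infty$ by a tangent object of Banach-Colmez type appears in \cite{IW}. Theorem~\ref{thm:limit} is in the spirit of Sen's theorem on ramification in $p$-adic Lie extensions \cite{Sen}, and a non-archimedean Kobayashi distance was studied by Cherry \cite{Che}. The product formula used in Lemma~\ref{lem:line} is familiar from the theory of canonical subgroups \cite{Kat}.

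\medbreak
\noindent{\bfseries Notation.}\quad
The prime $p$ is arbitrary. We write $\varpi$ for a uniformizer of $K$ and $e$ for the ramification index of $K/\Q_p$. We normalize $|p|=p^{-1}$, and fix a compatible system $(\zeta_{p^j})_j$ of primitive $p$-power roots of unity in $C$. All rigid spaces are over $C$, and all radii lie in $|C^\times|$. We write $B^d(r)$ for the closed polydisc of radius $r$, $\|\cdot\|_r$ for the supremum norm on it, and $\D^d$ for the open unit polydisc. A map from a polydisc is \emph{pointed} if it sends the origin to the base point of the target.

We often use the following two facts. First, a unit $u$ on an open or closed polydisc which takes the value $1$ satisfies $|u-1|<1$ everywhere. In particular, every unit has constant absolute value. Second, the Jacobian determinant of a map $B^d(r)\to\D^d$ has absolute value at most $r^{-d}$, and a pointed map $\D^d\to\D^{d'}$ sends $B^d(r)$ into $B^{d'}(r)$. We call the second fact the Schwarz lemma.

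\section{Notation on $p$-divisible groups}\label{sec:group}
\subsection{The classification over $\OO_C$}
Let $\Lambda$ be a finite free $\Z_p$-module. We put $\Lambda_C=\Lambda\otimes_{\Z_p}C$, with the norm whose unit ball is $\Lambda\otimes\OO_C$. Let $\T=\T_\Lambda$ be the rigid generic fiber of $\Lambda\otimes_{\Z_p}\widehat{\mathbb{G}}_m$, written multiplicatively. In a basis of $\Lambda$, it is the open polydisc $\{|u_i-1|<1\}$. For $r<1$, let $\T(r)$ be the subgroup $\{|u_i-1|\leq r\}$. The logarithm $\log\colon\T\to\Lambda_C$ has kernel $\Lambda\otimes\mu_{p^\infty}$ and is bounded on each $\T(r)$. It maps $\T(p^{-2})$ isomorphically onto the ball of radius $p^{-2}$, with inverse $\exp$.

\begin{thm}[{\cite[Theorem~B and Section~5.2]{SW}, \cite{Far}}]\label{thm:SW}
For a $p$-divisible group $G$ over $\OO_C$, let $\beta_G\colon\Lie G\otimes C\hookrightarrow T_pG\otimes C$ be the Hodge-Tate map. The functor $G\mapsto(T_pG,\operatorname{Im}\beta_G)$ is an equivalence onto the category of pairs $(\Lambda,W)$, where $\Lambda$ is a finite free $\Z_p$-module and $W\subset\Lambda_C$ is a $C$-subspace. Cartier duality identifies the rigid generic fiber of $G$ with
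\[
\GG_{\Lambda,W}:=\log^{-1}(W)\subset\T_\Lambda.
\]
This identification is the natural one on torsion points, and its derivative is $\beta_G$.
\end{thm}

Let $d=\dim W$. The identity component $\GG^0_{\Lambda,W}$ is the generic fiber of the formal group $G^0$, so formal coordinates identify it with $\D^d$. The \'etale groups correspond to the pairs with $W=0$. Hence the height of $G^0$ is the rank of the smallest direct summand $\Lambda'\subset\Lambda$ such that $W\subset\Lambda'_C$. When $W=Cw$ is a line, we denote this height by $\hgt(w)$.

\subsection{The Hodge norm}
\begin{defn}
Let $w_1,\dots,w_d\in\Lambda_C$ be linearly independent, and let $G$ be the $p$-divisible group attached to their span. Write $\Theta=w_1\wedge\dots\wedge w_d$ as $c$ times a generator of $\bigwedge^d\Lie G$. The \emph{Hodge norm} of $\Theta$ is $h_\Lambda(\Theta)=|c|$. We also put $h_\Lambda(0)=0$.
\end{defn}

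For a pointed map $g\colon B^d(r)\to\GG_{\Lambda,W}$, we put $\Jac g=\partial_1g(0)\wedge\dots\wedge\partial_dg(0)$. The Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
h_\Lambda(\Jac g)\leq r^{-d}.
\end{equation}
For the isomorphism $g_0\colon\D^d\to\GG^0_{\Lambda,W}$ given by formal coordinates, we have $h_\Lambda(\Jac g_0)=1$.

We compare nearby subspaces as follows. Fix $r$ with $p^{-2}\leq r<1$. If $a\in\End_C(\Lambda_C)$ is sufficiently small in terms of $r$, then
\[
\Phi_a(u)=u\cdot\exp(a\log u)
\]
defines an endomorphism of $\T(r)$ such that $\log\Phi_a(u)=(1+a)\log u$. It is an automorphism, with inverse $\Phi_{a'}$ where $1+a'=(1+a)^{-1}$. It fixes the torsion points, and it maps $\GG_{\Lambda,W}\cap\T(r)$ onto $\GG_{\Lambda,(1+a)W}\cap\T(r)$.

\begin{lem}\label{lem:norm}
\begin{enumerate}
\item If $\Lambda=\Lambda_1\oplus\Lambda_2$ and $\Theta_i$ is a wedge product of vectors of $\Lambda_{i,C}$, then $h_\Lambda(\Theta_1\wedge\Theta_2)=h_{\Lambda_1}(\Theta_1)h_{\Lambda_2}(\Theta_2)$. Here an empty product has norm $1$.
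\item The function $(w_1,\dots,w_d)\mapsto h_\Lambda(w_1\wedge\dots\wedge w_d)$ is continuous on linearly independent tuples.
\end{enumerate}
\end{lem}
\begin{prf}
(i) The equivalence of Theorem~\ref{thm:SW} respects direct sums.

(ii) A nearby tuple is obtained by applying $1+a$ with $a$ small. Fix $r$ as above. Since $g_0$ maps $B^d(r)$ into $\T(r)$, we may apply \eqref{eq:schwarz} to $\Phi_a\circ g_0$. This gives $h_\Lambda((1+a)\Theta)\leq r^{-d}h_\Lambda(\Theta)$. Using $a'$ in place of $a$, we get $h_\Lambda(\Theta)\leq r^{-d}h_\Lambda((1+a)\Theta)$. As $r$ can be arbitrarily close to $1$, the claim follows.
\end{prf}

For lines we have a sharper statement.

\begin{lem}\label{lem:line}
Let $0\neq w\in\Lambda_C$. For every $w'$ sufficiently close to $w$, we have the following.
\begin{enumerate}
\item If $\hgt(w')=\hgt(w)$, then $h_\Lambda(w')=h_\Lambda(w)$.
\item If $\hgt(w')>\hgt(w)$, then $h_\Lambda(w')>h_\Lambda(w)$.
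\end{enumerate}
\end{lem}
\begin{prf}
Let $G^0$ and $G'^0$ be the one-dimensional formal groups attached to $Cw$ and $Cw'$, with coordinates $\tau$ and $\tau'$. The series $[p](\tau)=p\tau+\cdots$ has Weierstrass degree $p^{\hgt(w)}$. Therefore
\begin{equation}\label{eq:product}
\prod_{0\neq P\in G^0[p](C)}|\tau(P)|=|p|,
\end{equation}
and the same formula holds for $G'^0$.

Choose $r\geq p^{-2}$, $r<1$, such that the disc $\{|\tau|\leq r\}$ contains $G^0[p](C)$. This disc lies in $\T(r)$. Write $w'=(1+a)w$ with $a$ small. Then $\Phi_a$ restricts to an injective map $\tau'=c\tau+\cdots$ from this disc to the generic fiber of $G'^0$, and $h_\Lambda(w')=|c|h_\Lambda(w)$. The function $\tau'/\tau$ has no zero on the disc, so $|\tau'|=|c||\tau|$ there. Since $\Phi_a$ maps $G^0[p](C)$ into $G'^0[p](C)$, the two instances of \eqref{eq:product} give
\[
|c|^{p^{\hgt(w)}-1}\prod_{P}|\tau'(P)|=1,
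\]
where $P$ runs over the $p^{\hgt(w')}-p^{\hgt(w)}$ remaining points of $G'^0[p](C)$. Each of them satisfies $|\tau'(P)|<1$. Hence $|c|=1$ in case (i), and $|c|>1$ in case (ii).
\end{prf}

\subsection{Lattices over $\OO_K$}
For $\Lambda=\OO_K^s$, the space $\Lambda_C$ is a product of copies of $C^s$ indexed by the embeddings of $K$ into $C$. We always regard $C^s$ as the factor belonging to the given inclusion $K\subset C$, and we write $h$ for $h_\Lambda$. Multiplication by $\varpi^N$ preserves every $C$-subspace of $C^s$. It follows that
\begin{equation}\label{eq:scale}
h_{\varpi^N\Lambda}(\Theta)=|\varpi|^{-Nd}h(\Theta)
\end{equation}
for every wedge product $\Theta$ of $d$ vectors of $C^s$.

Every $\Q_p$-linear form on $K^s$ is $\operatorname{Tr}_{K/\Q_p}\circ\,\xi$ for a unique $K$-linear form $\xi$, and its $C$-linear extension restricts to $\xi$ on $C^s$. Hence, for $0\neq w=(w_1,\dots,w_s)\in C^s$, we have
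\begin{equation}\label{eq:height}
\hgt(w)=[K:\Q_p]\dim_K(Kw_1+\dots+Kw_s).
\end{equation}
For $\rho\in C$, we put
\[
F(\rho)=h(\rho,-\rho^2,1,-\rho)\cdot h(\rho,1)^{n-2}.
\]

\begin{cor}\label{cor:jump}
Suppose that $[K(\rho):K]=2$. If $\rho'$ is sufficiently close to $\rho$ and $[K(\rho'):K]\neq 2$, then $F(\rho')>F(\rho)$.
\end{cor}
\begin{prf}
We have $\rho'\notin K$ because $K$ is closed in $C$. Thus $1,\rho',\rho'^2$ are linearly independent over $K$. By \eqref{eq:height}, the vectors $(\rho,1)$ and $(\rho',1)$ have the same height, while the height of $(\rho,-\rho^2,1,-\rho)$ increases from $2[K:\Q_p]$ to $3[K:\Q_p]$. Now apply Lemma~\ref{lem:line}.
\end{prf}

\section{Toroidal models over $\OO_C$}\label{sec:model}
\subsection{Residue polydiscs}
For a nonempty open convex polytope $P\subset\R^s$, let $A_P$ be the polyannulus
\[
\{(T_1,\dots,T_s)\in\mathbb{G}_m^s\mid(-\log|T_i|)_i\in P\}.
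\]

\begin{defn}
Let $Y$ be a smooth rigid space of dimension $d$. A \emph{toroidal model} of $Y$ is a flat formal $\OO_C$-scheme $\Yf$, locally topologically of finite presentation and with generic fiber $Y$, such that the formal fiber of each closed point is isomorphic to $A_P\times\D^{d-s}$ for some $s$ and $P$.
\end{defn}

A semistable model is toroidal. Indeed, at a point where it is smooth over $T_0\cdots T_s=c$ and all the $T_i$ vanish, the formal fiber is of this form with $P$ an open simplex. Polystable models give products of simplices, and toric degenerations give arbitrary rational polytopes.

Let $E\cong A_P\times\D^{d-s}$ be a formal fiber. As on an annulus, the Laurent expansion of a unit on $E$ has a single dominant term. Thus every unit is of the form $cT^bu$, where $c\in C^\times$, $b\in\Z^s$ and $|u-1|<1$ everywhere. We write $N(E)\cong\Z^s$ for the quotient of $\OO(E)^\times$ by the subgroup of units with $b=0$. For $y\in E(C)$, we put $\rk(y)=s$ and
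\[
D(y)=\{|T_i/T_i(y)-1|<1\text{ for all }i\}\times\D^{d-s}\subset E.
\]
This is isomorphic to $\D^d$. We call it the \emph{residue polydisc} of $y$. Every map from a polydisc to $E$ whose image contains $y$ factors through $D(y)$, because the $T_i$ pull back to units. In particular, $D(y)$ does not depend on the chosen coordinates.

\begin{lem}\label{lem:residue}
Let $f\colon\Yf'\to\Yf$ be a morphism of toroidal models. Let $y'$ be a $C$-point of the generic fiber of $\Yf'$, and put $y=f(y')$.
\begin{enumerate}
\item We have $f(D(y'))\subset D(y)$.
\item Suppose that $f$ is finite, and \'etale on the generic fiber. Then $\rk(y')\geq\rk(y)$. If equality holds, then $D(y')$ is a connected component of $f^{-1}(D(y))$.
\end{enumerate}
\end{lem}
\begin{prf}
Let $E'$ and $E$ be the formal fibers containing $y'$ and $y$. Since $f(E')\subset E$, (i) follows from the observation above.

In case (ii), $f^{-1}(E)$ is a disjoint union of finitely many formal fibers. So $E'\to E$ is finite \'etale and surjective. A monomial $T^b$ with $b\neq0$ has non-constant absolute value on $E$, hence also on $E'$. Therefore $N(E)\to N(E')$ is injective, which proves the inequality.

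Suppose that the ranks are equal. Let $Y'$ be the connected component of $f^{-1}(D(y))$ containing $y'$. We have $D(y')\subset Y'\subset E'$. For each torus coordinate $T'$ of $E'$, there is an integer $a\geq 1$ such that $T'^a=c\,f^*(T^b)\,u$ with $|u-1|<1$. Thus $(T'/T'(y'))^a$ reduces to $1$ at every point of $Y'(C)$. The reduction of $T'/T'(y')$ therefore takes only finitely many values on $Y'(C)$, and it is constant because $Y'$ is connected. This shows $Y'\subset D(y')$.
\end{prf}

\subsection{Models of the Lubin-Tate tower}
From now on, $\MM_\infty$ denotes the infinite-level Lubin-Tate space over $C$, with its right action of $\GL_n(K)$. For $m\geq1$, we put $K_m=1+\varpi^mM_n(\OO_K)$ and $\MM_m=\MM_\infty/K_m$. The image of $x\in\MM_\infty(C)$ in $\MM_m$ is denoted by $x_m$.

\begin{defn}\label{defn:tower}
Let $V\subset\MM_\infty$ be an open subspace.
\begin{enumerate}
\item A \emph{toroidal tower} over $V$ consists of an infinite set $S$ of positive integers $m$ such that $V$ is stable under $K_m$, and of toroidal models $\Vf_m$ of $V/K_m$ for $m\in S$. We require that the transition maps extend to finite morphisms $\Vf_{m'}\to\Vf_m$.
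\item A toroidal tower $(\Vf_m)_{m\in S}$ is \emph{Hecke compatible} if, for every $g\in\SL_n(K)$, there is a toroidal tower $(\Vf^g_m)_{m\in S_g}$ over $Vg$ with the following property. For each $m\in S_g$ there is an $m'\in S$ such that $g$ induces a map $V/K_{m'}\to Vg/K_m$ which extends to a morphism $\Vf_{m'}\to\Vf^g_m$.
\end{enumerate}
\end{defn}

\begin{rem}\label{rem:hecke}
A toroidal tower is Hecke compatible in each of the following two situations.
\begin{itemize}
\item The space $V$ is stable under $\SL_n(K)$, and the action extends to the pro-object $\{\Vf_m\}$. We then take $\Vf^g_m=\Vf_m$.
\item The tower extends to a system of toroidal models $\Vf_U$ of $V/U$, with finite transition maps, for all sufficiently small compact open subgroups $U$. We then take $\Vf^g_m=\Vf_{gK_mg^{-1}}$ for large $m$. No action of a non-compact group is needed here.
\end{itemize}
\end{rem}

\section{Main Theorem}\label{sec:main}
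A point $x\in\MM_\infty(C)$ gives a formal $\OO_K$-module $H$ over $\OO_C$ and an isomorphism of $K^n$ with its rational Tate module. The image of $\beta_H$ is a line in $C^n$, which we denote by $\HT(x)$. It belongs to
\[
\Omega(C)=\{[z_1:\dots:z_n]\mid z_1,\dots,z_n\text{ are linearly independent over }K\},
\]
and $\HT(xg)=g^{-1}\HT(x)$. We call $x$ \emph{special} if $\End_{\OO_K}(H)\neq\OO_K$. By Theorem~\ref{thm:SW}, this means that a non-scalar element of $M_n(K)$ preserves the line $\HT(x)$. Every CM point is special. We define a $\GL_n(K)$-stable subset of $\Omega(C)$ by
\[
Z=\bigl\{z\bigm|[K(\ell_1(z)/\ell_2(z)):K]=2\text{ for some nonzero $K$-linear forms }\ell_1,\ell_2\bigr\}.
\]

\begin{thm}\label{thm:main}
Let $n\geq 2$ and let $V$ be an open subspace of $\MM_\infty$.
\begin{enumerate}
\item If $V$ admits a Hecke compatible toroidal tower, then $\HT(x)\notin Z$ for every $x\in V(C)$.
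\item Suppose that $n\geq 3$ and that $V$ contains every non-special point of $\MM_\infty(C)$. Then $V$ admits no Hecke compatible toroidal tower. In particular, it admits no $\GL_n(K)$-equivariant tower of semistable models with finite transition maps.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:scope}
The locus which has to be removed thus contains hypersurfaces in every height. Only for $n=2$ do these consist of CM points. The theorem leaves open whether a model exists after the points above $Z$ are removed, and whether there is a toroidal tower which is not Hecke compatible. It says nothing about models at a single level, or about towers whose transition maps are not finite.
\end{rem}

\section{Local structure of $p$-adic Lie towers}\label{sec:tower}
In this section, $\Lambda$ is a Lie algebra which is finite free over $\Z_p$ and satisfies $[\Lambda,\Lambda]\subset p^2\Lambda$. We put $\Gamma_m=\exp(p^m\Lambda)$ and $\Gamma=\Gamma_0$. Every $p$-adic Lie group has an open subgroup of this form. For $l\leq m\leq 2l$, the Campbell-Hausdorff formula shows that $\lambda\mapsto\exp(p^l\lambda)$ induces a group isomorphism $\Lambda/p^{m-l}\Lambda\cong\Gamma_l/\Gamma_m$. Using $\zeta_{p^{m-l}}$, we identify this group with $\Lambda\otimes\mu_{p^{m-l}}\subset\T=\T_\Lambda$.

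\subsection{Logarithms of torsors}
Let $B=B^d(r)$. We write $\UU(B)$ for the group of pointed maps $B\to\T$. The logarithm is injective on $\UU(B)$, because $B$ is connected. We denote its image by $\LL(B)$. It is a $\Z_p$-module of $\Lambda_C$-valued functions on $B$, compatible with pullback along pointed maps.

\begin{lem}\label{lem:log}
\begin{enumerate}
\item If $L\colon B\to\Lambda_C$ satisfies $L(0)=0$ and $\|L\|_r\leq p^{-2}$, then $L\in\LL(B)$.
\item If $L=\sum_\nu a_\nu t^\nu\in\LL(B)$, then $\|a_\nu\|r^{\deg\nu}\leq\deg\nu$ for all $\nu$. In particular, for $j\geq1$, the norm of $L$ on $B^d(p^{-j}r)$ is at most $p^{-j}$, and that of its non-linear part is at most $p^{1-2j}$.
\end{enumerate}
\end{lem}
\begin{prf}
For (i), note that $\exp L\in\UU(B)$. For (ii), write $L=\log\kappa$. The logarithmic derivative $t_i\,\partial L/\partial t_i$ has norm at most $1$. Hence $|\nu_i|\,\|a_\nu\|r^{\deg\nu}\leq1$ for all $i$, and $|\nu_i|\geq1/\deg\nu$ whenever $\nu_i\neq0$.
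\end{prf}

Let $P\to B$ be a pro-\'etale $\Gamma$-torsor with a base point above the origin. We say that $P$ \emph{has level $l$} if $P/\Gamma_l\to B$ has a section through the base point. The preimage of this section is then a $\Gamma_l$-torsor, and its quotient by $\Gamma_{2l}$ is a torsor under $\Lambda\otimes\mu_{p^l}$. Since $\operatorname{Pic}(B)=0$, Kummer theory shows that this quotient is
\[
\{(t,v)\in B\times\T\mid v^{p^l}=\kappa(t)\}
\]
for some $\kappa\in\UU(B)$, unique up to $p^l$-th powers. We call $L=p^l\log\kappa$ a \emph{logarithm of $P$ of level $l$}. It is well defined modulo $p^{2l}\LL(B)$, and it is compatible with pullback along pointed maps.

\begin{lem}\label{lem:kummer}
Let $L$ be a logarithm of $P$ of level $l$, and let $l\leq m\leq2l$. Then $P$ has level $m$ if and only if $L\in p^m\LL(B)$. In this case, every logarithm $L'$ of level $m$ satisfies $L'-L\in p^{2l}\LL(B)$.
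\end{lem}
\begin{prf}
The $\Gamma_l/\Gamma_m$-torsor is given by $v^{p^{m-l}}=\kappa$. It is trivial if and only if $\kappa=\kappa_1^{p^{m-l}}$ for some $\kappa_1\in\UU(B)$, that is, if and only if $L=p^m\log\kappa_1$. The $\Gamma_m/\Gamma_{2l}$-torsor is then given by $v^{p^{2l-m}}=\kappa_1$. If $L'=p^m\log\kappa'$, it is also given by $v^{p^{2l-m}}=\kappa'$. Hence $\kappa'/\kappa_1$ is a $p^{2l-m}$-th power.
\end{prf}

\subsection{The map $\theta_x$}
Let $X$ be a smooth rigid space of dimension $d$, let $\widetilde X\to X$ be a pro-\'etale $\Gamma$-torsor, and let $x\in\widetilde X(C)$. In this section, we write $X_m=\widetilde X/\Gamma_m$, and $x_m$ for the image of $x$ in $X_m$. Choose local coordinates $t=(t_1,\dots,t_d)$ centered at $x_0$. For large $k$, they identify $B_k:=B^d(p^{-k})$ with a neighborhood of $x_0$. Let $P_k$ be the restriction of $\widetilde X$ to $B_k$, with base point $x$. We put $l(k)=\lfloor9k/10\rfloor$.

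\begin{lem}\label{lem:theta}
For all large $k$, the torsor $P_k$ has level $l(k)$. If $L_k$ is a logarithm of $P_k$ of this level, then the derivatives $dL_k(0)$ converge to a linear map
\[
\theta_x\colon T_{x_0}X\to\Lambda_C,
\]
and $\|dL_k(0)-\theta_x\|\leq p^{3-4k/5}$. The map $\theta_x$ is independent of the coordinates and of the $L_k$.
\end{lem}
\begin{prf}
A finite \'etale cover splits near a $C$-point. So, for any fixed $l$, the torsor $P_k$ has level $l$ when $k$ is large. Suppose that $P_k$ has a logarithm $L$ of level $l\geq38$. By Lemma~\ref{lem:log}, the norm of $L$ on $B_{k+40}$ is at most $p^{-l-40}$, so that $L\in p^{l+38}\LL(B_{k+40})$. By Lemma~\ref{lem:kummer}, $P_{k+40}$ has level $l+38$. Since $38/40>9/10$, the first assertion follows by iteration.

By Lemma~\ref{lem:kummer}, we have $L_{k+1}-L_k\in p^{2l(k)}\LL(B_{k+1})$. Lemma~\ref{lem:log} (ii) then gives
\[
\|dL_{k+1}(0)-dL_k(0)\|\leq p^{k+1-2l(k)}\leq p^{3-4k/5}.
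\]
This proves the convergence and the estimate. Finally, let $B'_k$ and $L'_k$ come from a second choice. There is a constant $c\geq 0$ with $B_{k+c}\subset B'_k$ for large $k$, and $L_{k+c}-L'_k\in p^{2l(k)}\LL(B_{k+c})$. The same estimate shows that the two limits agree.
\end{prf}

\subsection{Convergence to a $p$-divisible group}
We put
\[
\Theta_x=\theta_x(\partial/\partial t_1)\wedge\dots\wedge\theta_x(\partial/\partial t_d).
\]
If $X$ is an open subspace of $B^d(1)$, we take for $t$ the standard coordinates, translated to $x_0$. In this case we define the \emph{Kobayashi volume} of $X_m$ at $x$ by
\[
J_m(x)=\sup_f|\det d\bar f(0)|.
\]
Here $f$ runs over the maps $B^d(1)\to X_m$ with $f(0)=x_m$, and $\bar f$ is the composite of $f$ with $X_m\to X$.

\begin{thm}\label{thm:limit}
Suppose that $\theta=\theta_x$ is injective. Let $W$ be its image, and put $\GG=\GG_{\Lambda,W}$.
\begin{enumerate}
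\item For large $m$, there are an open subgroup $\GG_m\subset\GG$ and an open immersion $\GG_m\to X_m$ sending $1$ to $x_m$, whose composite with $X_m\to X$ is $v\mapsto p^m\theta^{-1}(\log v)$. Every affinoid subdomain of $\GG$ is contained in $\GG_m$ for all large $m$.
\item If $X$ is an open subspace of $B^d(1)$, then
\[
\lim_{m\to\infty}p^{md}J_m(x)=h_\Lambda(\Theta_x)^{-1}.
\]
\end{enumerate}
\end{thm}
\begin{prf}
Let $m$ be large. We put
\[
k=\lfloor2m/3\rfloor,\quad l=l(k),\quad k'=\lfloor19m/20\rfloor,\quad\mu=\lfloor m/10\rfloor.
\]
Then $l=3m/5+O(1)$, so that $l\leq m$ and $m+\mu\leq2l$. On $B_{k'}$, the non-linear part of $L_k$ has norm at most $p^{1-l-2(k'-k)}$ by Lemma~\ref{lem:log}. The linear part of $L_k-\theta$ has norm at most $p^{3-4k/5-k'}$ by Lemma~\ref{lem:theta}. Both bounds are $O(p^{-7m/6})$. By Lemma~\ref{lem:log} (i), we obtain
\begin{equation}\label{eq:linear}
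L_k-\theta\in p^{m+\mu}\LL(B_{k'}).
\end{equation}

(i) The $\Gamma_l/\Gamma_m$-torsor over $B_{k'}$ through $x_m$ is an open subspace of $X_m$. The series $\exp(p^{-l}\theta(t))$ converges on $B_{k'}$, since $k'-l$ is large. By \eqref{eq:linear}, this torsor is isomorphic to
\[
\{(t,v)\in B_{k'}\times\T\mid v^{p^{m-l}}=\exp(p^{-l}\theta(t))\},
\]
and we may assume that $x_m$ corresponds to $(0,1)$. On this space we have $t=p^m\theta^{-1}(\log v)$. So the projection to $\T$ identifies it with the open subgroup
\[
\GG_m=\{v\in\GG\mid v^{p^{m-l}}\in\exp(p^{-l}\theta(B_{k'}))\}.
\]
Let $v$ range over an affinoid subdomain of $\GG$. As $m-l$ and $m-k'$ tend to infinity, we have $v^{p^{m-l}}=\exp(p^{m-l}\log v)$ and $p^m\log v\in\theta(B_{k'})$ for large $m$. This proves (i).

(ii) Fix a radius $r<1$. By (i), the polydisc $g_0(B^d(r))\subset\GG$ maps to $X_m$ for large $m$. After rescaling it to radius $1$, we get
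\[
p^{md}J_m(x)h_\Lambda(\Theta_x)\geq r^d.
\]

For the opposite inequality, let $f\colon B^d(1)\to X_m$ be a pointed map. The torsor $\bar f^*\widetilde X$ has level $m$. Let $p^m\log\kappa$ be a logarithm of this level, where $\kappa\in\UU(B^d(1))$, and put
\[
E=p^{-m}\theta\circ\bar f-\log\kappa=\sum_\nu e_\nu t^\nu.
\]
Let $\rho\leq r$ be the largest radius such that $\bar f(B^d(\rho))\subset B_{k'}$. On $B^d(\rho)$, the function $L_k\circ\bar f$ is a logarithm of level $l$ of the same torsor. Lemma~\ref{lem:kummer} and \eqref{eq:linear} show that $E\in p^\mu\LL(B^d(\rho))$. On the other hand, the coefficients of $\bar f$ are integral. By Lemma~\ref{lem:log} (ii), we thus have the two estimates
\[
\|e_\nu\|\rho^{\deg\nu}\leq p^{-\mu}\deg\nu,\qquad
\|e_\nu\|\rho^{\deg\nu}\leq\max(p^m\|\theta\|,\deg\nu)\,r^{\deg\nu}.
\]
We use the first for $\deg\nu\leq m^2$ and the second for $\deg\nu>m^2$. It follows that $\|E\|_\rho\leq p^{-2}$ once $m$ exceeds a bound independent of $f$.

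The norm $\|\log\kappa\|_r$ is bounded in terms of $r$. Since $\theta$ is injective, we deduce that $\|\bar f\|_\rho=O(p^{-m})$, uniformly in $f$. For large $m$ this is less than $p^{-k'}$. The maximality of $\rho$ then forces $\rho=r$.

Now $g=\kappa\exp(E)$ is a pointed map $B^d(r)\to\T$ with $\log g=p^{-m}\theta\circ\bar f$. So it takes values in $\GG$. Applying \eqref{eq:schwarz} to $g$ and taking the supremum over $f$, we get
\[
p^{md}J_m(x)h_\Lambda(\Theta_x)\leq r^{-d}
\]
for large $m$. Letting $r$ tend to $1$ proves (ii).
\end{prf}

\begin{cor}\label{cor:const}
Let $X=\D^d$, and let $x,y\in\widetilde X(C)$ be points such that $\theta_x$ and $\theta_y$ are injective. Suppose that, for infinitely many $m$, the points $x_m$ and $y_m$ lie in one connected component of $X_m$, and that this component is isomorphic to $\D^d$. Then $h_\Lambda(\Theta_x)=h_\Lambda(\Theta_y)$.
\end{cor}
\begin{prf}
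The map from such a component to $X$ is \'etale. Its Jacobian determinant is therefore a unit on $\D^d$, and has constant absolute value. By the Schwarz lemma, this constant equals both $J_m(x)$ and $J_m(y)$. Now apply Theorem~\ref{thm:limit} (ii).
\end{prf}

\section{Linearization of the Lubin-Tate space}\label{sec:LT}
\subsection{The universal cover and the period maps}
We recall the facts that we need from \cite[Sections~3, 6 and~7]{SW}. Fix $x\in\MM_\infty(C)$, and let $H$ be the corresponding formal $\OO_K$-module. Let $\widetilde H$ be the generic fiber of its universal cover. It is a $K$-vector space object which contains the rational Tate module, and we identify the latter with $K^n$ by means of $x$.

Consider the Lie algebra of the universal vector extension of $H$, tensored with $C$. Let $M$ be the direct summand on which $K$ acts through the inclusion $K\subset C$. It has dimension $n$, and it is an extension of $\lf=\Lie H\otimes C$ by a space $\omega$ of dimension $n-1$. We choose a splitting $M=\omega\oplus\lf$. The quasi-logarithm is then a $K$-linear map
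\[
(\alpha,\log)\colon\widetilde H\to\omega\oplus\lf,
\]
whose second component is induced by the logarithm of $H$. We use the following facts.
\begin{itemize}
\item Let $\alpha_x\colon C^n\to\omega$ be the $C$-linear extension of $\alpha|_{K^n}$, and put $\beta_x=\beta_H$. The Hodge-Tate sequence
\begin{equation}\label{eq:HT}
0\to\lf\xrightarrow{\beta_x}C^n\xrightarrow{\alpha_x}\omega\to0
\end{equation}
is exact.
\item The space $\MM_\infty$ is a locally closed subspace of $\widetilde A:=\Hom_K(K^n,\widetilde H)$. The group $\GL_n(K)$ acts by composition on the right, and $x$ is the inclusion $K^n\subset\widetilde H$.
\item The Gross-Hopkins period map sends $s\in\MM_\infty$ to the hyperplane of $M$ spanned by the quasi-logarithms of the values of $s$. It is invariant under $\GL_n(K)$, and it is \'etale on each $\MM_m$ \cite{HG}.
\item By the isomorphism with the Drinfeld tower \cite{FGL,SW}, the map $\HT\colon\MM_\infty\to\Omega$ is a pro-\'etale torsor under the multiplicative group of a division algebra. In particular, it is continuous, open and surjective on $C$-points.
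\end{itemize}

The hyperplanes near $\omega$ are the graphs of linear maps $t\in\Hom_C(\omega,\lf)$. Thus $t$ gives local coordinates on each $\MM_m$ at $x_m$, and a point $s$ above $t$ satisfies
\begin{equation}\label{eq:period}
\log s=t\circ\alpha(s).
\end{equation}

\subsection{Computation of $\theta_x$}
Let $N\geq2e$ and $\Lambda=\varpi^NM_n(\OO_K)$. Then $\Lambda\cdot\Lambda\subset p^2\Lambda$ and $\Gamma_j=K_{N+ej}$. So Section~\ref{sec:tower} applies to the torsor $\MM_\infty\to\MM_N$.

\begin{prop}\label{prop:LT}
For $t\in\Hom_C(\omega,\lf)$, we have
\[
\theta_x(t)=\beta_x\circ t\circ\alpha_x\in M_n(C)\subset\Lambda_C.
\]
In particular, $\theta_x$ is injective and independent of $N$, and $\theta_{xg}=\Ad(g^{-1})\theta_x$ for $g\in\GL_n(K)$. If $z$ is a column vector spanning $\HT(x)$, then the image of $\theta_x$ is
\[
W_z=\{z\varphi\mid\varphi\text{ is a row vector with }\varphi z=0\}.
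\]
\end{prop}
\begin{prf}
The last assertions follow from the first and from \eqref{eq:HT}. Put $\theta'(t)=\beta_x\circ t\circ\alpha_x$. It suffices to show that, for large $k$, the function $\theta'$ is a logarithm of $P_k$ of level $l=l(k)$. Implied constants below do not depend on $k$.

We regard $\widetilde A$ as the universal cover of a $p$-divisible group $A\cong H^n$ whose Tate module is the lattice $\Lambda\subset M_n(K)\subset\widetilde A$. Theorem~\ref{thm:SW}, applied to $A$, gives a homomorphism $\iota\colon\widetilde A\to\T$. It satisfies $\log\iota(\delta)=\beta_x\circ\log\delta$, and it restricts to the natural map $M_n(K)\to\Lambda\otimes\mu_{p^\infty}$ with kernel $\Lambda$. We put
\[
\iota_j(\delta)=\iota(p^{-j}\delta),\qquad\widetilde A^\circ=\iota^{-1}(\T(p^{-2})).
\]
The open subgroup $\widetilde A^\circ$ is a $\Lambda$-torsor over an affinoid. Hence it is quasi-compact, and $\alpha$ is bounded on it. It is stable under right multiplication by $M_n(\OO_K)$.

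Let $\widetilde B_k\subset\MM_\infty$ be the $\Gamma_l$-torsor over $B_k$ which contains $x$. For $s\in\widetilde B_k$, put $\delta(s)=s-x$. For $\gamma\in\Gamma_l$, we have
\begin{equation}\label{eq:delta}
\delta(s\gamma)=\delta(s)+(\gamma-1)+\delta(s)(\gamma-1).
\end{equation}
The $\widetilde B_k$ form a decreasing sequence of quasi-compact open subsets with intersection $\{x\}$. So $\delta$ takes values in $\widetilde A^\circ$ when $k$ is large. Since $\log x=0$, equation \eqref{eq:period} then shows that $\log\delta$ has norm $O(p^{-k})$.

We claim that $\delta$ takes values in $p^l\widetilde A^\circ$. The function $\log\iota_l(\delta)$ has norm $O(p^{l-k})$, which is at most $p^{-2}$ for large $k$. Therefore
\[
\iota_l(\delta)=\zeta\cdot\exp(\log\iota_l(\delta))
\]
for a locally constant function $\zeta\colon\widetilde B_k\to\Lambda\otimes\mu_{p^\infty}$. In \eqref{eq:delta}, we have $\iota_l(\gamma-1)=1$ and $\iota_l(\delta(s)(\gamma-1))\in\T(p^{-2})$. Thus $\zeta$ is invariant under $\Gamma_l$, and it descends to the connected space $B_k$. As $\zeta(x)=1$, we get $\zeta=1$. This proves the claim.

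By the claim, $\alpha(\delta)$ has norm $O(p^{-l})$. So \eqref{eq:period} gives
\[
\beta_x\circ\log\delta=\theta'(t)+E,\qquad\|E\|=O(p^{-k-l}).
\]
For large $k$ we have $\|p^{-2l}E\|\leq p^{-2}$. We may therefore define
\[
v=\iota_{2l}(\delta)\exp(-p^{-2l}E)\colon\widetilde B_k\to\T.
\]
It satisfies $\log v=p^{-2l}\theta'(t)$. By the claim, $v^{p^l}$ takes values in $\T(p^{-2})$, so that
\begin{equation}\label{eq:v}
v^{p^l}=\exp(p^{-l}\theta'(t)).
\end{equation}
Let $\gamma=\exp(p^l\lambda)$ with $\lambda\in\Lambda$. Then $\gamma-1\equiv p^l\lambda\pmod{p^{2l}\Lambda}$, and $\delta(s)(\gamma-1)\in p^{2l}\widetilde A^\circ$. By \eqref{eq:delta}, the ratio $v(s\gamma)/v(s)$ is the product of $\lambda\otimes\zeta_{p^l}$ and an element of $\T(p^{-2})$. The logarithm of this ratio vanishes, because $t$ is invariant under $\gamma$. Hence the ratio equals $\lambda\otimes\zeta_{p^l}$. Thus $v$ identifies $\widetilde B_k/\Gamma_{2l}$ with the Kummer torsor \eqref{eq:v}, as required.
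\end{prf}

\section{Proof of the main theorem}\label{sec:prf}
Let $(\Vf_m)_{m\in S}$ be a Hecke compatible toroidal tower over $V$, and fix $x\in V(C)$. For $y\in V(C)$, we write $y\sim x$ if $y_m\in D(x_m)$ for every $m\in S$. We fix $m_0\in S$ and coordinates $D(x_{m_0})\cong\D^{n-1}$, and we use them to define $\Theta_y\in\bigwedge^{n-1}M_n(C)$ for all $y\sim x$. We write $h$ for the Hodge norm with respect to $M_n(\OO_K)$.

\begin{lem}\label{lem:equal}
If $y\sim x$, then $h(\Ad(g^{-1})\Theta_y)=h(\Ad(g^{-1})\Theta_x)$ for every $g\in\SL_n(K)$.
\end{lem}
\begin{prf}
Let $(\Vf^g_m)_{m\in S_g}$ be as in Definition~\ref{defn:tower}. By Lemma~\ref{lem:residue} (i), we have $(yg)_m\in D((xg)_m)$ for every $m\in S_g$. By Lemma~\ref{lem:residue} (ii), the rank of $(xg)_m$ is non-decreasing in $m$, and it is at most $n-1$. So we can choose $N\in S_g$ with $N\geq2e$ such that this rank is constant for $m\geq N$, and such that infinitely many elements of $S_g$ are congruent to $N$ modulo $e$.

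Put $X=D((xg)_N)\cong\D^{n-1}$. For $m\in S_g$ with $m\geq N$, the polydisc $D((xg)_m)$ is a connected component of the preimage of $X$, again by Lemma~\ref{lem:residue} (ii). Corollary~\ref{cor:const} and \eqref{eq:scale} therefore give
\[
h(\Theta'_{xg})=h(\Theta'_{yg}),
\]
where $\Theta'$ is formed with the coordinates of $X$.

Choose $m'\in S$ with $m'\geq m_0$ such that $g$ extends to a morphism $\Vf_{m'}\to\Vf^g_N$. The maps $D(x_{m'})\to D(x_{m_0})$ and $g\colon D(x_{m'})\to X$ are \'etale maps between open polydiscs, so their Jacobian determinants have constant absolute value. By Proposition~\ref{prop:LT}, it follows that
\[
\Theta'_{xg}=b_x\Ad(g^{-1})\Theta_x,\qquad\Theta'_{yg}=b_y\Ad(g^{-1})\Theta_y
\]
with $|b_x|=|b_y|\neq0$. This proves the lemma.
\end{prf}

\begin{prop}\label{prop:F}
Let $\ell_1,\ell_2$ be the first two rows of a matrix in $\SL_n(K)$. For $y\in\MM_\infty(C)$, put $\rho(y)=\ell_1(z)/\ell_2(z)$, where $z$ spans $\HT(y)$. If $y\sim x$, then $F(\rho(y))=F(\rho(x))$.
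\end{prop}
\begin{prf}
Write the given matrix as $g_1^{-1}$. Let $z$ be the vector spanning $g_1^{-1}\HT(y)$ with $z_2=1$, so that $z_1=\rho:=\rho(y)$. Let $e_1^*,\dots,e_n^*$ be the standard row vectors, and let $E_{ij}$ be the matrix units. The matrices
\[
w_j=z(e_j^*-z_je_2^*)\qquad(j\neq2)
\]
form a basis of $W_z$. By Proposition~\ref{prop:LT}, we have
\[
\Ad(g_1^{-1})\Theta_y=c(y)\bigwedge_{j\neq2}w_j
\]
for some $c(y)\in C^\times$.

Let $I$ be $\{2\}$ or $\{1,2\}$, and let $I'$ be its complement in $\{1,\dots,n\}$. For $a\geq0$, let $d_a\in\SL_n(K)$ be the diagonal matrix with entries $\varpi^{a\#I'}$ at the indices in $I$, and $\varpi^{-a\#I}$ at the indices in $I'$. Then $\Ad(d_a^{-1})$ multiplies the $I\times I'$ block by $\varpi^{-na}$ and the $I'\times I$ block by $\varpi^{na}$. It fixes the two diagonal blocks. As $a\to\infty$, we thus have
\begin{align*}
\varpi^{na}\Ad(d_a^{-1})w_j&\longrightarrow\sum_{i\in I}z_iE_{ij}&&\text{for }j\in I',\\
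\Ad(d_a^{-1})w_1&\longrightarrow\rho E_{11}-\rho^2E_{12}+E_{21}-\rho E_{22}&&\text{if }I=\{1,2\}.
\end{align*}
These limits are nonzero and are supported on disjoint sets of entries. By Lemma~\ref{lem:norm}, we obtain
\[
\lim_{a\to\infty}|\varpi|^{na\#I'}\,h\bigl(\Ad((g_1d_a)^{-1})\Theta_y\bigr)=
\begin{cases}
|c(y)|\,h\bigl(\bigwedge_{j\neq2}E_{2j}\bigr)&\text{if }I=\{2\},\\
|c(y)|\,F(\rho(y))&\text{if }I=\{1,2\}.
\end{cases}
\]
By Lemma~\ref{lem:equal}, the left hand side does not change when $y$ is replaced by $x$. The first case gives $|c(y)|=|c(x)|$, and the second then gives $F(\rho(y))=F(\rho(x))$.
\end{prf}

\begin{lem}\label{lem:move}
Every neighborhood of $\HT(x)$ in $\Omega(C)$ contains a point $\HT(y)\notin Z$ with $y\sim x$.
\end{lem}
\begin{prf}
Let $K'$ be the compositum of the quadratic extensions of $K$. It is finite over $K$. The points whose coordinates are linearly independent over $K'$ are dense in $\Omega(C)$, and none of them lies in $Z$.

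After shrinking the given neighborhood, we may assume that it is a ball $\Omega'$. Choose $m\in S$ so large that $\Omega'$ is stable under $K_m$, and that $\rk(x_{m'})=\rk(x_m)$ for all $m'\in S$ with $m'\geq m$. Since $\HT$ is open, there is a point $y'\in V(C)$ with $y'_m\in D(x_m)$ and $\HT(y')\in\Omega'\setminus Z$.

Let $m'\in S$ with $m'\geq m$. By Lemma~\ref{lem:residue} (ii), the map $D(x_{m'})\to D(x_m)$ is finite \'etale, hence surjective. So the closed subsets
\[
\{\gamma\in K_m\mid(y'\gamma)_{m'}\in D(x_{m'})\}
\]
of $K_m$ are nonempty. They decrease with $m'$ by Lemma~\ref{lem:residue} (i). By compactness they have a common element $\gamma$. The point $y=y'\gamma$ satisfies $y\sim x$, and $\HT(y)=\gamma^{-1}\HT(y')$ lies in $\Omega'\setminus Z$.
\end{prf}

\begin{prf}[Proof of Theorem~\ref{thm:main}]
(i) Suppose that $\HT(x)\in Z$, and take $\ell_1,\ell_2$ as in the definition of $Z$. They are linearly independent. After multiplying $\ell_1$ by a scalar, we may assume that they are the first two rows of a matrix in $\SL_n(K)$. Then $[K(\rho(x)):K]=2$. By Lemma~\ref{lem:move}, there are points $y\sim x$ such that $\rho(y)$ is arbitrarily close to $\rho(x)$ and $[K(\rho(y)):K]\neq2$. Corollary~\ref{cor:jump} gives $F(\rho(y))>F(\rho(x))$ for such a point. This contradicts Proposition~\ref{prop:F}.

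(ii) By (i), Remark~\ref{rem:hecke} and the surjectivity of $\HT$, it suffices to find a line in $Z$ which is preserved only by the scalars in $M_n(K)$. Let $K''$ be the compositum of all extensions of $K$ of degree at most $n$, which is finite over $K$. Choose $\rho$ of degree $2$ over $K$. Choose $z_3,\dots,z_n\in C$ such that $1,z_3,\dots,z_n$ are linearly independent over $K''$. Then the line spanned by $z={}^t(\rho,1,z_3,\dots,z_n)$ belongs to $Z$.

Suppose that $\xi z=cz$ with $\xi\in M_n(K)$ and $c\in C$. The eigenvalue $c$ lies in $K''$. Since $n\geq3$, we may look at the third coordinate:
\[
cz_3=(\xi_{31}\rho+\xi_{32})+\sum_{j=3}^n\xi_{3j}z_j.
\]
By linear independence over $K''$, we get $c=\xi_{33}\in K$. The coordinates of $z$ are linearly independent over $K$, so $(\xi-c)z=0$ forces $\xi=c$. Hence the points of $\MM_\infty(C)$ above this line are non-special, and (ii) follows.
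\end{prf}

\begin{thebibliography}{DRC24}

\bibitem[BW16]{BW}
M.~Boyarchenko and J.~Weinstein, \emph{Maximal varieties and the local Langlands correspondence for $GL(n)$}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[Che96]{Che}
W.~Cherry, \emph{A non-Archimedean analogue of the Kobayashi semi-distance and its non-degeneracy on abelian varieties}, Illinois J. Math. \textbf{40} (1996).

\bibitem[DRC24]{DRC}
G.~Dospinescu and J.~E.~Rodr\'iguez Camargo, \emph{A Jacquet-Langlands functor for $p$-adic locally analytic representations}, preprint, 2024.

\bibitem[Far19]{Far}
L.~Fargues, \emph{Groupes analytiques rigides $p$-divisibles}, Math. Ann. \textbf{374} (2019).

\bibitem[FGL08]{FGL}
L.~Fargues, A.~Genestier and V.~Lafforgue, \emph{L'isomorphisme entre les tours de Lubin-Tate et de Drinfeld}, Progress in Mathematics, vol.~262, Birkh\"auser, 2008.

\bibitem[HG94]{HG}
M.~J.~Hopkins and B.~H.~Gross, \emph{Equivariant vector bundles on the Lubin-Tate moduli space}, Topology and representation theory, Contemp. Math., vol.~158, Amer. Math. Soc., 1994.

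\bibitem[HT01]{HT}
M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Annals of Mathematics Studies, vol.~151, Princeton University Press, 2001.

\bibitem[IT20]{IT}
N.~Imai and T.~Tsushima, \emph{Affinoids in the Lubin-Tate perfectoid space and simple supercuspidal representations I: tame case}, Int. Math. Res. Not. (2020).

\bibitem[IW20]{IW}
A.~B.~Ivanov and J.~Weinstein, \emph{The smooth locus in infinite-level Rapoport-Zink spaces}, Compos. Math. \textbf{156} (2020).

\bibitem[Kat73]{Kat}
N.~M.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Modular functions of one variable III, Lecture Notes in Math., vol.~350, Springer, 1973.

\bibitem[Oni26]{Oni}
H.~Onishi, \emph{Geometric realization of the local Langlands and local Jacquet-Langlands correspondences for $\mathrm{GL}_n$ in a partially ramified case}, arXiv:2611.34018.

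\bibitem[Pan22]{Pan}
L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[RC22]{RC}
J.~E.~Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid spaces}, preprint, 2022.

\bibitem[Sen72]{Sen}
S.~Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. \textbf{17} (1972).

\bibitem[SW13]{SW}
P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).

\bibitem[Tak26]{Tak}
Y.~Takaya, \emph{Geometry around unramified CM points}, arXiv:2609.24667.

\bibitem[Tok20]{Tok}
K.~Tokimoto, \emph{Affinoids in the Lubin-Tate perfectoid space and special cases of the local Langlands correspondence}, Math. Ann. \textbf{377} (2020).

\bibitem[Wei16]{Wei}
J.~Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. \textbf{205} (2016).

\bibitem[Yos10]{Yos}
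T.~Yoshida, \emph{On non-abelian Lubin-Tate theory via vanishing cycles}, Algebraic and arithmetic structures of moduli spaces, Adv. Stud. Pure Math., vol.~58, Math. Soc. Japan, 2010.

\end{thebibliography}

\end{document}
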